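# UNDECIDABLE PROBLEMS FOR GROUPS GENERATED BY DEHN TWISTS

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed surface of large genus, no algorithm decides whether given Dehn twists 1) generate a free group or 2) generate the mapping class group. We also show that no algorithm decides whether two Lefschetz fibrations of a fixed large genus are isomorphic.

## §0. Introduction

Write $S_g$ for the closed oriented surface of genus $g$, and $M(S)$ for the mapping class group of a surface $S$, with the boundary fixed pointwise. A *curve* is an essential simple closed curve, usually taken up to isotopy. We write $D_c$ for the right-handed twist about $c$, $(c,c')$ for geometric intersection number, and $\mathbb F_h$ for the free group of rank $h$.

Given curves $a_1,\dots,a_h$, put $\Gamma=\langle D_{a_1},\dots,D_{a_h}\rangle$. Hamidi-Tehrani [H] asked when $\Gamma\cong\mathbb F_h$. For $h=2$ this happens exactly when $(a_1,a_2)\ge2$ ([H], [Is]). For $h\ge3$ he gave a sufficient condition on the intersection numbers. Later, Kolay [Kol] classified the groups generated by three twists on the torus, and Koberda [Kob] showed that large powers of twists generate right-angled Artin groups.

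We prove that the general question has no effective answer. All curves in our theorems are non-separating, so an algorithm may receive each one as a word in generators of $M(S_g)$ applied to a fixed curve.

**Theorem 0.1.** *There is a number $h$ with the following property. For every sufficiently large $g$ there are curves $a_1,\dots,a_{h-1}$ and a computable sequence of curves $c_1,c_2,\dots$ on $S_g$ such that*
$$\langle D_{a_1},\dots,D_{a_{h-1}},D_{c_\nu}\rangle\cong\mathbb F_h\quad\text{or}\quad\mathbb F_{h-2}*\mathbb Z^2,$$
*and no algorithm decides, given $\nu$, which case occurs.*

So every effectively checkable sufficient condition for freeness misses some free groups generated by twists.

At the other extreme, one can ask whether $\Gamma$ is the whole mapping class group.

**Theorem 0.2.** *For every sufficiently large $g$ there is a computable sequence of sets of curves $A_\nu$ on $S_g$, of bounded size, whose twists generate either $M(S_g)$ or a subgroup of infinite index. No algorithm decides, given $\nu$, which case occurs.*

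A *positive factorization* is a sequence of right-handed twists whose product is $1$. For $g\ge2$, these classify genus $g$ Lefschetz fibrations over the sphere, once they are taken up to Hurwitz moves and simultaneous conjugation ([Kas], [Ma]). Auroux [A1] asked whether Hurwitz equivalence is decidable in this setting.

**Theorem 0.3.** *For every sufficiently large $g$, no algorithm decides whether two positive factorizations in $M(S_g)$ are Hurwitz equivalent, with or without simultaneous conjugation. Hence the isomorphism problem for genus $g$ Lefschetz fibrations over the sphere is unsolvable.*

The closest earlier results allow arbitrary group elements in place of twists. Kazachkov [Kaz] found a finitely generated free subgroup with undecidable membership problem in a right-angled Artin group, and hence in mapping class groups. Yang and Zhang [YZ] deduced that freeness is undecidable for integer matrices. In §3 we use Kazachkov's theorem, and the device of [YZ] of adding a free factor $\mathbb Z^2$. Miller showed that generation is undecidable in products of free groups, using Mihailova's subgroups (see [Mi]), and §4 borrows that idea. We know of no earlier proof that generation is undecidable in $M(S_g)$, even for arbitrary mapping classes. Liberman and Teicher [LT] showed that Hurwitz equivalence is undecidable for tuples of arbitrary braids.

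Our main tool concerns the second theme of [H], the "unexpected" reducible elements of $\Gamma$. Theorem 2.1 says that they can be prescribed at will. Any finite list of mapping classes of a surface with one boundary component is induced by a basis of a subsurface stabilizer, inside a free group generated by twists on a larger surface. The twists carry the subsurface away one band at a time, and bring it back by the desired map.

We do not estimate the least possible $g$ and $h$, and we leave the following open (compare [H, Question 0.2]).

**Question 0.4.** *Is it decidable whether $\Gamma$ is relatively pseudo-Anosov in the sense of [H]?*

In §1 we collect facts about twists and prove two ping-pong lemmas.

In §2 we construct free groups generated by twists with prescribed reducible elements.

In §3 we prove Theorem 0.1, and in §4 we prove Theorem 0.2.

§5 treats Lefschetz fibrations.

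## §1. Basics

We use [FM] for standard facts about mapping class groups. Algebraic intersection number is written $u\cdot v$, with its sign chosen so that (1) below holds.

**Lemma 1.1.**

1. *In homology, $D_c^t(v)=v+t(v\cdot c)c$.*
2. *If $(c,d)=1$, then $D_d\in\langle D_c,D_{D_d(c)}\rangle$.*
3. *$D_c$ preserves every normal subgroup of $\pi_1(S)$ that contains $c$.*

*Proof.* (1) is standard. For (2), the braid relation gives $D_{D_d(c)}=D_c^{-1}D_dD_c$. For (3), $D_c$ changes a loop only by inserting conjugates of $c^{\pm1}$. ♠

In this section $P,Q,Q'$ denote subsurfaces of $S_g$ with one boundary component and genus at least 2. A curve *cuts* $Q$ if it cannot be isotoped off $Q$. If $c,c'$ cut $Q$, let $d_Q(c,c')$ be the diameter of the union of their projections to the curve complex of $Q$. It is $M(Q)$-invariant and satisfies the triangle inequality.

**Lemma 1.2** ([MM2], [Be]). *There is a constant $\kappa>0$ such that:*

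1. *$d_Q(c,c')\le\kappa$ whenever $c,c'$ are disjoint and cut $Q$.*
2. *If $(\partial Q,\partial Q')>0$ and $d_{Q'}(c,\partial Q)>\kappa$, then $c$ cuts $Q$ and $d_Q(c,\partial Q')\le\kappa$.* ♠

**Lemma 1.3** (Ping-pong on subsurfaces). *Suppose $P$ has genus less than $g/2$, and $F<M(S_g)$ fixes a non-separating curve $\rho\subset P$. Let $J<M(P)$ be normalized by the stabilizer of $P$ in $F$, and assume*
$$d_P(\rho,u\rho)>4\kappa\quad\text{for all }u\in J-\{1\}.$$
*For $Q=fP$ with $f\in F$, put $J_Q=fJf^{-1}$. Then the groups $J_Q$ generate their free product, and*
$$\langle F,J\rangle=\Big(\mathop{*}_{Q\in F\cdot P}J_Q\Big)\rtimes F.$$

*Proof.* Let $Q\ne Q'$ be translates of $P$. They are not disjoint, since both contain $\rho$. They are not nested and do not cover $S_g$, since they have the same genus, which is less than $g/2$. So their boundaries intersect. Both boundaries miss $\rho$.

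Let $X_Q$ be the set of curves $c$ that cut $Q$ and have $d_Q(c,\rho)>2\kappa$. If $c\in X_{Q'}$, then $d_{Q'}(c,\partial Q)>\kappa$, so Lemma 1.2 gives $d_Q(c,\rho)\le2\kappa$. This last inequality also holds for $c=\rho$. In both cases, every $u\in J_Q-\{1\}$ satisfies
$$d_Q(uc,\rho)\ge d_Q(u\rho,\rho)-d_Q(uc,u\rho)>2\kappa.$$
Thus every non-empty reduced word in the groups $J_Q$ sends $\rho$ into some $X_Q$. It therefore moves $\rho$, and does not lie in $F$. Finally, $F$ permutes the $J_Q$ by conjugation. ♠

The group $\overline M(P)=M(P)/\langle D_{\partial P}\rangle$ acts on the curve complex of $P$. This complex is hyperbolic, and pseudo-Anosov orbits are quasi-geodesics [MM1]. The action is acylindrical [Bo]: for each $\epsilon$, only boundedly many elements move two sufficiently distant points by at most $\epsilon$. The next lemma is of a known kind (compare [AD], [Lo]).

**Lemma 1.4** (Moving a subgroup far away). *Let $\Lambda_1,\Lambda_2<\overline M(P)$ be torsion-free groups fixing vertices $c_1,c_2$ respectively. Let $\psi$ be pseudo-Anosov and let $R>0$. For large $n$, the groups $\Lambda_1$ and $\psi^n\Lambda_2\psi^{-n}$ generate their free product, and every element of it outside $\Lambda_1$ moves $c_1$ by more than $R$.*

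*Proof.* We claim that the Gromov products of $\psi^nc_2$ and $u\psi^nc_2$ at $c_1$ are bounded, for $n\ge0$ and $u\in\Lambda_1-\{1\}$.

A geodesic from $c_1$ to $\psi^nc_2$ passes uniformly close to $\psi^ic_1$ for $0\le i\le n$. So if the claim fails, there are a constant $\epsilon$ and non-trivial elements $u_l\in\Lambda_1$, $l\ge1$, such that $u_l$ moves each of $c_1,\psi c_1,\dots,\psi^lc_1$ by at most $\epsilon$. By acylindricity the $u_l$ take finitely many values. One of them therefore fixes the attracting point of $\psi$ at infinity. All its powers fix this point and $c_1$, so they move the points $\psi^ic_1$, $i\ge0$, by a uniformly bounded amount. By acylindricity it has finite order, a contradiction.

The same argument applies to $\Lambda_2$ and $\psi^{-1}$. Let $K$ bound both families of Gromov products. Put $z=\psi^nc_2$, and let $L$ be the distance from $c_1$ to $z$.

An element of the abstract free product outside $\Lambda_1$ has the form $w=u_0v_1u_1\cdots v_lu_l$ with $l\ge1$. Here $u_i\in\Lambda_1$, $v_i\in\psi^n\Lambda_2\psi^{-n}$, and only $u_0,u_l$ may be trivial. In the sequence
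$$c_1,\quad u_0z,\quad u_0v_1c_1,\quad u_0v_1u_1z,\quad\dots,\quad wc_1,$$
consecutive points are at distance $L$, and the Gromov product at each corner is at most $K$. By the local-to-global principle for hyperbolic spaces, its endpoints are more than $R$ apart once $L$ is large. ♠

## §2. Free groups generated by twists with prescribed reducible elements

**Theorem 2.1.** *Let $P_0$ have genus $p\ge1$ and one boundary component, and let $\phi_1,\dots,\phi_r$ be homeomorphisms of $P_0$ fixing its boundary. Let $P\supset P_0$ have genus $p+1$ and one boundary component, and extend the $\phi_j$ by the identity. For all sufficiently large $g$, there are an embedding $P\subset S_g$ and a set $X$ of $3(2p+1)(r+1)$ non-separating curves with the following properties.*

1. *The twists $D_x$, $x\in X$, freely generate a group $F$.*
2. *The stabilizer of $P$ in $F$ has a free basis $f_1,\dots,f_r$, where $f_j$ has a representative that agrees with $\phi_j$ on $P$.*
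3. *Some non-separating curve $\rho\subset P$ misses $P_0$ and all $x\in X$.*
4. *For each $x\in X$ there is a curve $\mu_x$ disjoint from $P$ with $(x,\mu_x)=1$. Suppose $\Phi$ is a map from $P$ to a connected graph, constant outside $P_0$, and each $\Phi\phi_j$ is homotopic to $\Phi$ relative to $P-P_0$. Then $\Phi$ extends to $S_g$ so that all $x$ and $\mu_x$ have null-homotopic images.*

The proof takes up this section. Put $n=2p+1$ and $\phi_0=\mathrm{id}$.

**The model for $P$.** Let $\Delta$ be a disc, and let $o\subset\Delta$ be a small disc meeting $\partial\Delta$ in an arc. Join $\partial o$ to $n+2$ marked points by disjoint legs. Take $P$ to be the double cover of $\Delta$ branched at these points. The disc $o$ lifts to two discs $O^-,O^+$, and each leg lifts to an arc from $O^-$ to $O^+$. In order along $\partial o$, call these arcs
$$\sigma_1,\ \sigma_2,\ \xi_n,\dots,\xi_1.$$
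The interval $o\cap\partial\Delta$ comes after them.

Choose a subdisc containing the last $n$ marked points, meeting their legs in terminal segments, and missing $o$ and the first two legs. We identify its preimage with $P_0$.

The surface $P$ is a thickening of the union of $O^\pm$ and the $n+2$ arcs. Let $\alpha_1,\dots,\alpha_n$ be the cocores of the bands around $\xi_1,\dots,\xi_n$. They are disjoint proper arcs in $P-O^\pm$. Each $\alpha_i$ crosses $\xi_i$ once and misses the other $n+1$ arcs.

From now on an *arc* runs from $O^-$ to $O^+$, avoids these discs otherwise, and has both endpoints over one point of $\partial o$. We call that point its *position*. Two disjoint arcs, joined up inside $O^\pm$, form a curve.

**Routes.** For each $j=0,\dots,r$ we will draw a sequence of arcs $\xi^j_1,\dots,\xi^j_{4n}$, called the $j$-th *route*.

- For $i\le n$, we take $\xi^j_i=\phi_j(\xi_i)$. These arcs are *inner*.
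- For $n<i\le3n$, the arc belongs to this route only. These arcs are *middle*.
- For $i>3n$, the arc is the same for all $j$. These arcs are *final*.

Middle and final arcs are called *outer*. Give the outer arcs distinct positions in $o\cap\partial\Delta$, so that the indices of each route occur along $\partial o$ in the order
$$n,\dots,1,\quad 2n,\dots,n+1,\quad 3n,\dots,2n+1,\quad 4n,\dots,3n+1.$$
We will arrange that
$$\text{all the }\xi^j_i\text{ miss }\sigma_1,\sigma_2,\quad\text{and}\quad\xi^j_i\cap\xi^j_{i'}=\emptyset\ \text{ for }0<|i-i'|\le n.\tag{$*$}$$

For $0\le k\le3n$, let $\Theta^j_k$ be the ribbon graph with vertices $O^\pm$ and edges $\sigma_1,\sigma_2,\xi^j_{k+1},\dots,\xi^j_{k+n}$. For $1\le k\le3n$, let $x^j_k$ be the curve formed by $\xi^j_k$ and $\xi^j_{k+n}$. These curves make up $X$.

**Lemma 2.2.** *Assume $(*)$, and let $x=x^j_k$. For a suitable sign, $E_x=D_x^{\pm1}$ carries $\Theta^j_{k-1}$ to $\Theta^j_k$ up to isotopy. It takes $\xi^j_k$ to $\xi^j_{k+n}$ and preserves the two vertices and all other edges.*

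*Proof.* The arcs $\sigma_1,\sigma_2,\xi^j_k,\dots,\xi^j_{k+n}$ are disjoint and have the same cyclic order at $O^-$ and at $O^+$. So a neighborhood of their union with $O^\pm$ is again a double branched cover of a disc, with the arcs lying over legs. By our choice of positions, the legs of $\xi^j_k$ and $\xi^j_{k+n}$ are adjacent. One of the two half-twists exchanging their tips takes the first leg to the second, up to sliding its foot, and fixes the other legs. This half-twist lifts to $D_x^{\pm1}$. ♠

**Homology.** Assign to an arc $\eta$ the homology class of the loop $\eta\sigma_2^{-1}$, and denote this class by $\eta$ too. Thus $x^j_k=\xi^j_{k+n}-\xi^j_k$.

Let $V<H_1(P)$ be spanned by $\xi_1,\dots,\xi_n$. It contains $H_1(P_0)$, so it is $\phi_j$-invariant, and $\xi^j_1,\dots,\xi^j_n$ is a basis of $V$ for each $j$. Let $U$ be the direct sum of $V$ and the free abelian group on the outer arcs.

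Call a pair of arcs *free* in either of two cases:

- they lie on one route, their indices differ by more than $n$, and at least one is middle;
- they are middle arcs of different routes.

Any choice of real values on the free pairs, antisymmetric in the pair, determines an alternating form $b$ on $U_{\mathbb R}=U\otimes\mathbb R$ that vanishes on all non-free pairs from a common route. Here the pairing of $V$ with a middle arc of route $j$ is specified on the basis $\xi^j_1,\dots,\xi^j_n$. Let $\mathcal B$ be the vector space of these forms.

**Lemma 2.3.** *There is an alternating form $\omega$ on $U$ with the following property. For every integral $b\in\mathcal B$ and all sufficiently large $g$, the outer arcs can be drawn in $S_g\supset P$ so that $(*)$ holds, $U$ embeds in $H_1(S_g)$ with $U\cap H_1(P)=V$, and the intersection form on $U$ is $\omega+b$.*

*Proof.* For route arcs with distinct positions, $\eta\cdot\eta'$ is their signed number of crossings plus a term $\pm1$ that depends only on the order of the positions. These terms define $\omega$. So we need to prescribe the signed numbers of crossings.

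Cap off $P$ with a disc. Draw the final arcs in this disc. Draw each middle arc $\eta$ of route $j$ in the disc too, except that it passes through $P$ along $|b(\xi^j_i,\eta)|$ parallel copies of $\phi_j(\alpha_i)$ for each $i\le n$, in the direction given by the sign. This gives the required crossings with inner arcs. Outer arcs of a common route do not cross each other, or themselves, inside $P$.

By finger moves, we can give each pair of outer arcs as many crossings of both signs in the disc as we wish. Any crossing in the disc can be removed by attaching a tube and leading one strand over it. Remove all self-crossings and all crossings of non-free pairs of outer arcs. For each free pair of outer arcs, remove enough crossings to leave the signed total prescribed by $b$.

Finally, lead each outer arc over one more tube, its *private tube*. The meridian of this tube meets that arc once, and misses $P$ and all other arcs. This shows that $U$ embeds and that $U\cap H_1(P)=V$. Unused tubes give any larger genus. ♠

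**The graph of positions of $P$.** Let $\mathcal G$ be the graph made of $r+1$ paths of length $3n$, with a common initial vertex $s_0$ and a common terminal vertex. The $k$-th edge of the $j$-th path is $x^j_k$. To the $k$-th vertex $s$ of that path attach the group
$$V_s=\langle\xi^j_{k+1},\dots,\xi^j_{k+n}\rangle<U.$$
At the two common vertices this does not depend on $j$, and $V_{s_0}=V$.

For $x=x^j_k$ write $\xi_x=\xi^j_k$. If $x$ runs from $s$ to $s'$, Lemma 2.2 gives
$$E_xV_s=V_{s'},\qquad E_x^t(\xi_x)=\xi_x+tx.\tag{$**$}$$

**Lemma 2.4.** *There is an integral $b\in\mathcal B$ such that:*

1. *for distinct $x,y\in X$, we have $b(x,y)\ne0$, and $b(\xi_x+tx,y)\ne0$ for all integers $t\ne0,1$;*
2. *if the edge $y$ is not incident to the vertex $s$, then $b(v_{s,y},y)\ne0$ for some $v_{s,y}\in V_s$.*

*Proof.* Call a form in $\mathcal B$ *elementary* if it is $\pm1$ on one free pair and $0$ on the others. We first show that each single condition holds for some elementary form.

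For (1), we find a free pair consisting of an arc of $x$ not in $y$ and an arc of $y$ not in $x$. If the routes differ, take a middle arc of each. For $x^j_k$ and $x^j_l$ with $k<l$, take the indices $k$ and $l+n$, unless $k\le n$ and $l>2n$; in that case take $k$ and $l$. The corresponding elementary form has $b(x,y)=\pm1$, and $b(\xi_x+tx,y)$ equals $\pm t$ or $\pm(1-t)$.

For (2), it suffices to find a free pair consisting of an arc of $s$ and an arc of $y$. If $s$ is not on the path containing $y$, take a middle arc of each. Otherwise let $y=x^j_l$, and let $s$ be the $k$-th vertex of path $j$. If $l>k+1$, use the pair found above for $x^j_{k+1}$ and $x^j_l$. If $l<k$, take the indices $k+n$ and $l$, unless $l\le n$ and $k>2n$; in that case take $k+n$ and $l+n$.

So each condition excludes a proper hyperplane of $\mathcal B$. As $t\to\pm\infty$, the hyperplanes $b(\xi_x+tx,y)=0$ converge to the hyperplane $b(x,y)=0$. Hence the excluded set is closed and has measure zero. Its complement is a non-empty open cone, which contains an integral point. ♠

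*Proof of Theorem 2.1.* Fix $b$ as in Lemma 2.4. We play ping-pong in the projective space of $U_{\mathbb R}$. As in [H, §3], it works because the intersection numbers are large and comparable.

For $x\in X$, the set
$$K_x=\{[x]\}\cup\{[\xi_x+tx]:t\in\mathbb Z,\ t\ne0,1\}$$
is compact. It misses the projectivization of $V_{\mathbb R}$, since each of its points has a non-zero coefficient on a middle arc. Choose $v_0\in U_{\mathbb R}$ with $b(v_0,x)\ne0$ and $[v_0]\notin K_x$ for all $x$. Choose a compact neighborhood $N_x$ of $K_x$ that misses $[v_0]$, the projectivization of $V_{\mathbb R}$, and the hyperplanes $b(\cdot,y)=0$ for $y\ne x$.

Now apply Lemma 2.3 to $\lambda b$, where $\lambda$ is a large integer. Then
$$D_y^t(v)=v+t\big(\omega(v,y)+\lambda b(v,y)\big)y.$$
As $\lambda\to\infty$, this converges projectively to $[y]$. The convergence is uniform in $t\ne0$ and on compact sets where $b(\cdot,y)\ne0$. So we can fix $\lambda$ such that, for all $t\ne0$,
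$$D_y^t(N_x)\subset N_y\ \ (x\ne y),\qquad D_y^t[v_0]\in N_y,\qquad D_y^t[v_{s,y}]\in N_y.$$

A non-empty reduced word in the twists sends $[v_0]$ into some $N_y$, so it is not the identity. This proves (1).

For (2), let $w_j=E_{x^j_{3n}}\cdots E_{x^j_1}$. By Lemma 2.2, each $w_j\phi_j$ carries $\Theta^0_0$ to the common ribbon graph $\Theta^j_{3n}$, by the same isomorphism. So the maps $w_j\phi_j$ restrict to isotopic embeddings of $P$. Hence $f_j=w_j^{-1}w_0$ has a representative equal to $\phi_j$ on $P$. By (1), the elements $f_1,\dots,f_r$ freely generate the subgroup of $F$ given by closed edge paths in $\mathcal G$ at $s_0$.

Conversely, let $w\in F$ be a reduced word preserving $P$. It preserves $U\cap H_1(P)=V$. Apply its syllables to $V$ one at a time. Suppose we have reached $V_s$, and the next syllable is $E_y^t$. There are three cases.

- The edge $y$ starts at $s$ and $t=1$, or it ends at $s$ and $t=-1$. Then we reach $V_{s'}$, where $s'$ is the other end of $y$.
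- The edge $y$ is incident to $s$, but $t$ is any other non-zero exponent. By $(**)$, the image contains a vector representing a point of $K_y$.
- The edge $y$ is not incident to $s$. The image contains $E_y^t(v_{s,y})$, which represents a point of $N_y$.

In the last two cases, all later syllables keep this point in $\bigcup N_x$, which contradicts $wV=V$. So $w$ follows an edge path from $s_0$. The path ends at $s_0$, since every other $V_s$ contains an outer arc. This proves (2).

For (3), let $\rho$ be the curve formed by $\sigma_1$ and $\sigma_2$.

For (4), let $\mu_x$ be the meridian of the private tube of a middle arc of $x$. Extend $\Phi$ by a constant, except on the private tubes. Map each private tube through its projection to an interval, onto a loop of our choosing. In this way we can give each outer arc any image in the fundamental group of the graph. Give $\xi^j_k$ the image of $\xi_i$, where $i\equiv k\pmod n$. The inner arcs already have these images, by hypothesis. Then every $x$ and every $\mu_x$ has trivial image. ♠

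## §3. Groups generated by twists: freeness

Let $A$ be the right-angled Artin group whose commutation graph is a pentagon.

**Theorem 3.1** (Kazachkov [Kaz]; see also [YZ, Proposition 3.2]). *The group $A$ has a finitely generated free subgroup $H$ such that no algorithm decides whether a given element of $A$ lies in $H$.* ♠

*Proof of Theorem 0.1.* By [Kob], $A$ embeds in $M(P_0)$ for some surface $P_0$ of positive genus with one boundary component. Apply Theorem 2.1 to a free basis $\phi_1,\dots,\phi_r$ of $H$, with $g>2(p+1)$. Let $F_P$ be the stabilizer of $P$ in $F$. The map
$$\theta:F_P\to H,\qquad f_j\mapsto\phi_j,$$
is an isomorphism, and $f\in F_P$ conjugates $M(P)$ in the same way as $\theta(f)$.

The group $A$ is torsion-free, embeds in $\overline M(P)$, and fixes $\rho$. Apply Lemma 1.4 to $A$ and the group generated by twists about two disjoint non-isotopic non-separating curves. We obtain two such curves $e,e'\subset P$, with $B=\langle D_e,D_{e'}\rangle\cong\mathbb Z^2$, such that $\langle A,B\rangle=A*B$ and every element outside $A$ moves $\rho$ by more than $4\kappa$.

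Let
$$J=\mathop{*}_{a\in A}aBa^{-1}$$
be the normal closure of $B$ in $A*B$. It meets $A$ trivially and is normalized by $F_P$, so Lemma 1.3 applies. Choose a set $T$ of representatives for $F/F_P$. Then
$$\langle F,J\rangle=\Big(\mathop{*}_{(\tau,a)\in T\times A}B_{\tau,a}\Big)\rtimes F,\qquad B_{\tau,a}=\tau aBa^{-1}\tau^{-1}.$$

For $a\in A$ put
$$\Gamma_a=\langle D_x\ (x\in X),\ D_e,\ D_{a(e')}\rangle.$$
This group is generated by $h=|X|+2$ twists. Only the last curve depends on $a$, and it is computable from a word for $a$.

Suppose $a\notin H$. Write an element of $F$ as $\tau f$, with $\tau\in T$ and $f\in F_P$. It conjugates $D_e$ into $B_{\tau,\theta(f)}$, and $D_{a(e')}$ into $B_{\tau,\theta(f)a}$. Since $\theta$ is injective and $H\cap Ha=\emptyset$, all these free factors are different. So the $F$-conjugates of the two twists freely generate a free group, which meets $F$ trivially. Therefore
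$$\Gamma_a=F*\langle D_e\rangle*\langle D_{a(e')}\rangle\cong\mathbb F_h.$$

Suppose $a=\theta(f)\in H$. Then $f^{-1}D_{a(e')}f=D_{e'}$, so $\Gamma_a=\langle F,B\rangle$. Distinct elements of $F$ conjugate $B$ to distinct factors in the free product above. Therefore
$$\Gamma_a=F*B\cong\mathbb F_{h-2}*\mathbb Z^2.$$

Let $a$ run through all words in the generators of $A$. Theorem 3.1 finishes the proof. ♠

**Corollary 3.2.** *For these $g$ and $h$, no computable function of the numbers $(a_i,a_j)$ bounds the length of a shortest relation among $D_{a_1},\dots,D_{a_h}$ whenever a relation exists.*

*Proof.* Intersection numbers are computable, and $M(S_g)$ has solvable word problem. Such a bound would therefore decide freeness. ♠

## §4. Groups generated by twists: generating $M(S_g)$

We use the Adian–Rabin construction in the following form. It results from applying [Mi, Lemma 3.6] to $\mathbb Z*L$, where $L$ is finitely presented with unsolvable word problem.

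**Theorem 4.1.** *There is a computable sequence of finite presentations $L_\nu=\langle y_1,\dots,y_k\mid R_\nu\rangle$, with $k$ and $|R_\nu|$ fixed, such that either $L_\nu$ is trivial or $y_1$ has infinite order in $L_\nu$. No algorithm decides which case occurs.* ♠

Let $Y$ be a rose with fundamental group $\mathbb F=\langle y_0,\dots,y_k\rangle$. Then $L_\nu$ is the quotient of $\mathbb F$ by the words $y_0$ and $y_0w$, $w\in R_\nu$. Each of these words belongs to some basis of $\mathbb F$.

Let $Z$ have genus $k+1$ and one boundary component, with standard generators $a_0,b_0,\dots,a_k,b_k$. Choose a map $\Phi_0:Z\to Y$ that sends $\partial Z$ to the base point and induces $a_i\mapsto y_i$, $b_i\mapsto1$.

Remove a disc with boundary $m$ from $Z$, and call the result $Z_1$. Let $\Pi_1$ be the kernel of $M(Z_1)\to M(Z)$, the disc-pushing group. It is a central extension of $\pi_1(Z)$ by $\langle D_m\rangle$. If a simple loop $c$ passes through the removed disc, and $c',c''$ are its push-offs to the two sides, then $D_{c'}D_{c''}^{-1}\in\Pi_1$ lies over $c^{\pm1}$ [FM, §4.2].

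Glue $Z_1$ along $m$ to a mirror copy $Z_2$, with disc-pushing group $\Pi_2$. Attach a pair of pants to the two remaining boundary circles. The result is a surface $P_0$ with one boundary component, in which $m$ is non-separating. Define $\Phi:P\to Y$ to be $\Phi_0$ on both $Z_1$ and $Z_2$, and constant elsewhere.

Let $u_1,\dots,u_r$ generate $\Pi_1$. Let $\phi_j$ act as $u_j$ on $Z_1$, as its mirror image on $Z_2$, and trivially elsewhere. Since $u_j$ is isotopic to the identity in $Z$, the maps $\Phi_0u_j$ and $\Phi_0$ are homotopic relative to $\partial Z$. Using the same homotopy on both halves shows that $\Phi\phi_j\simeq\Phi$ relative to $P-P_0$.

Apply Theorem 2.1 to the $\phi_j$. By part (4), $\Phi$ extends to $S_g$ and gives an epimorphism
$$q:\pi_1(S_g)\to\mathbb F$$
whose kernel contains $m$ and all the curves $x$ and $\mu_x$.

**Lemma 4.2.** *If $(d,m)=1$ and $i\in\{1,2\}$, then $u(d)\in\ker q$ for some $u\in\Pi_i$.*

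*Proof.* The curve $d$ meets $Z_i$ in one arc ending on $m$, and possibly in other arcs with both ends on $\partial Z$. An element $u\in\Pi_i$ does not change the homotopy classes in $Z$ of the other arcs. It changes the first arc by appending the loop along which the disc is pushed. Since $\pi_1(Z)\to\mathbb F$ is onto, we can choose this loop to make $q(u(d))$ trivial. ♠

**Lemma 4.3.** *There is a finite set $C$ of curves in $\ker q$, each meeting $m$ once, whose twists together with $\Pi_1$ generate $M(S_g)$.*

*Proof.* Choose a system of Lickorish generating curves that contains $m$. Each of its curves $c$ is non-separating and has $(c,m)\le1$. If $(c,m)=0$, choose $d$ meeting each of $c$ and $m$ once. Then $D_c(d)$ also meets $m$ once, and $D_c\in\langle D_d,D_{D_c(d)}\rangle$ by Lemma 1.1(2).

So $M(S_g)$ is generated by finitely many twists about curves that meet $m$ once. Move each of these curves into $\ker q$ by an element of $\Pi_1$, using Lemma 4.2. ♠

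*Proof of Theorem 0.2.* Every automorphism of $\mathbb F$ is induced by a homeomorphism of $Z$, because the Nielsen generators are induced by sliding, flipping and permuting handles. So each of the words $y_0$ and $y_0w$, $w\in R_\nu$, is the image under $\Phi_0$ of a non-separating curve in $Z$, up to conjugacy. Such a curve can be found by search.

Let $C_\nu$ consist of these curves and $b_0,\dots,b_k$. They normally generate the kernel of $\pi_1(Z)\to L_\nu$. Isotope each $c\in C_\nu$ to pass through the removed disc, and put
$$A_\nu=X\cup C\cup\{m\}\cup\{c',c'':c\in C_\nu\}.$$
Let $\Gamma_\nu$ be generated by the twists about these curves. Let $K_\nu$ be the kernel of the composition $\pi_1(S_g)\to\mathbb F\to L_\nu$. Every curve of $A_\nu$ lies in $K_\nu$.

Suppose $L_\nu$ is trivial. The element $f_j\in\Gamma_\nu$ conjugates $\Pi_1$ as $u_j$ does. Hence $\Gamma_\nu\cap\Pi_1$ is normal in $\Pi_1$. It contains $D_m$, and it contains elements lying over all $c\in C_\nu$, which normally generate $\pi_1(Z)$. So $\Pi_1<\Gamma_\nu$, and Lemma 4.3 gives $\Gamma_\nu=M(S_g)$.

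Suppose $y_1$ has infinite order in $L_\nu$. By Lemma 1.1(3), $\Gamma_\nu$ preserves $K_\nu$. The curve $b_1\subset Z_1$ lies in $K_\nu$. But $D_{a_1}^t(b_1)$ maps to a conjugate of $y_1^{\pm t}$, so it does not lie in $K_\nu$ for $t\ne0$. Thus no non-trivial power of $D_{a_1}$ lies in $\Gamma_\nu$, and $\Gamma_\nu$ has infinite index.

Theorem 4.1 finishes the proof. ♠

## §5. Application: Lefschetz fibrations

We keep the notation of §4. A *Hurwitz move* replaces consecutive factors $(s,t)$ by $(sts^{-1},s)$, or does the reverse. It does not change the *monodromy group* $G(W)$, the group generated by the factors of $W$. We write $WW'$ for concatenation, and $W^f$ for the result of replacing each factor $s$ by $fsf^{-1}$. The first lemma is well known (see [A2]).

**Lemma 5.1.** *Let $W,W'$ be positive factorizations. Then $WW'$ is Hurwitz equivalent to $W'W$, and to $W(W')^f$ for every $f\in G(W)$.*

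*Proof.* A twist $s$ can be moved across $W'$ in two ways. If we conjugate $s$, we get $sW'\sim W's$, because the product of $W'$ is $1$. If we conjugate the factors of $W'$, we get $sW'\sim(W')^ss$. So $W'$ can be placed anywhere in $W$, and can be conjugated by any factor of $W$ or its inverse. ♠

**Lemma 5.2.** *For large $g$, there is a positive factorization $W$ in $M(S_g)$ that has $D_m$ as a factor and has all its curves in $\ker q$.*

*Proof.* Write $g=2k+1+e$ with $e\ge2$. Choose a closed Riemann surface $\Sigma$ of genus $k+1$ and a simply branched holomorphic map $\beta:\Sigma\to\mathbb P^1$ of degree $2e$. Choose $\gamma:\mathbb P^1\to\mathbb P^1$ of degree two, with no critical value in common with $\beta$. The curve
$$\{(z,t):\beta(z)=\gamma(t)\}\subset\Sigma\times\mathbb P^1$$
is smooth, and its homology class is even. Take a double cover branched along it.

Projection to $t$ makes this cover a Lefschetz fibration. A regular fiber $S'$ is a double cover of $\Sigma$ branched at $2e$ points, so it has genus $g$. The normalization of a singular fiber is a double cover branched at $2e-2>0$ points. It is therefore connected, and its fundamental group maps onto $\pi_1(\Sigma)$.

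Composing with an epimorphism $\pi_1(\Sigma)\to\mathbb F$ gives $q':\pi_1(S')\to\mathbb F$, which kills all vanishing cycles. Let $v$ be one of them. Cut $S'$ along $v$ and cap off with two discs. The result is a closed surface $S'_v$ of genus $g-1$, on which $q'$ still induces an epimorphism. The same holds for $q$ on the surface $(S_g)_m$ obtained by cutting along $m$, since that surface contains $Z$.

By [GKZ], any two epimorphisms from a closed orientable surface group onto a given free group differ by an automorphism of the surface group. So some homeomorphism $S'_v\to(S_g)_m$ identifies our two epimorphisms. We may take it to preserve orientation, since the standard epimorphism factors through a handlebody and is unchanged by a reflection. After an isotopy it matches the capping discs, and so it gives a homeomorphism $S'\to S_g$ taking $v$ to $m$.

Both $q$ and $q'$ now factor through
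$$\pi_1(S_g)/\langle\!\langle m\rangle\!\rangle=\pi_1((S_g)_m)*\mathbb Z,$$
and they agree on the first factor. Pushing one capping disc around a loop multiplies the generator of $\mathbb Z$ by that loop. Since the first factor maps onto $\mathbb F$, a suitable push makes $q'=q$. The monodromy of the fibration is the required $W$. ♠

**Lemma 5.3.** *One can compute a positive factorization $W_\nu$ with all its curves in $K_\nu$ and with $\Gamma_\nu<G(W_\nu)$.*

*Proof.* We use twisted fiber sums, as in [Kor]. Suppose $W'$ has all its curves in $K_\nu$, and $D_c\in G(W')$. Let $d\in K_\nu$ be a curve with $(c,d)=1$. By Lemma 1.1, the factorization $W'(W')^{D_d}$ has all its curves in $K_\nu$, and its monodromy group contains $G(W')$ and $D_d$.

We start with $W$. It therefore suffices to join $m$ to every curve of $A_\nu$ by a chain of curves in $K_\nu$ in which consecutive curves meet once.

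The curves of $C$ meet $m$ once. Next, let $d$ be one of the curves $c'$, $c''$ or $\mu_x$. It is non-separating and disjoint from $Z_2$. Choose a curve meeting each of $m$ and $d$ once, and move it into $\ker q$ by an element of $\Pi_2$, using Lemma 4.2. It still meets each of $m$ and $d$ once. Finally, each $x\in X$ meets $\mu_x$ once.

These chains can be found by search, since intersection numbers and membership in $\ker q$ are computable. ♠

*Proof of Theorem 0.3.* Choose $g_1,\dots,g_l\in M(S_g)$ such that the twists about $g_1(m),\dots,g_l(m)$ generate $M(S_g)$. Compare the positive factorizations
$$W_\nu\,\underbrace{W\cdots W}_{l}\qquad\text{and}\qquad W_\nu\,W^{g_1}\cdots W^{g_l}.$$

If $L_\nu$ is trivial, then $G(W_\nu)=M(S_g)$, and the two are Hurwitz equivalent by Lemma 5.1.

Otherwise the monodromy group of the first preserves $K_\nu$, so it is a proper subgroup, as we saw in §4. The monodromy group of the second is $M(S_g)$. So the two are inequivalent, even after simultaneous conjugation.

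By Theorem 4.1, no algorithm decides which case occurs. ♠
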